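\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,centering]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amssymb}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bbG}{\mathbb{G}}
\newcommand{\bbP}{\mathbb{P}}
\newcommand{\calC}{\mathcal{C}}
\newcommand{\calG}{\mathcal{G}}
\newcommand{\calI}{\mathcal{I}}
\newcommand{\calJ}{\mathcal{J}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calO}{\mathcal{O}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\calU}{\mathcal{U}}
\newcommand{\frakg}{\mathfrak{g}}
\newcommand{\fraki}{\mathfrak{i}}
\newcommand{\frakm}{\mathfrak{m}}
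\newcommand{\frakp}{\mathfrak{p}}
\newcommand{\frakt}{\mathfrak{t}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\Gr}{\mathrm{Gr}}
\newcommand{\Res}{\mathrm{R}}
\newcommand{\sw}{\mathrm{sw}}
\newcommand{\ad}{\mathrm{ad}}
\newcommand{\spc}{\mathrm{sc}}
\newcommand{\gr}{\mathrm{gr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Lie}{\operatorname{Lie}}
\newcommand{\pot}[1]{[\![#1]\!]}
\newcommand{\rpot}[1]{(\!(#1)\!)}
\numberwithin{equation}{section}

\begin{document}

\title{Deformations of affine flag varieties}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the infinitesimal deformations of the full affine flag variety of a simply connected, absolutely almost simple, residually split group over a local function field. They correspond bijectively to the deformations of a pointed cover of formal disks. They are therefore unobstructed, and the number of moduli is given by a Swan conductor. We also construct universal parahoric groups over the integers and lift the Schubert varieties to characteristic $0$, including those of odd unitary groups in characteristic $2$.
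\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Let $k$ be a finite field of characteristic $p$. The flag varieties of a split reductive $k$-group are rigid. This theorem of Demazure \cite{Dem77}, which extends one of Bott \cite{Bot57}, is a geometric counterpart to the classification of such groups by discrete data. Over $F=k\rpot{t}$, the affine Dynkin diagram is a much weaker invariant: if $p=2$ or $3$, infinitely many wildly ramified groups can share it. One would like to know how their affine flag varieties fit together, whether they have deformations that do not come from groups, and how they relate to the Kac--Moody flag varieties of characteristic $0$.

Let $G$ be a simply connected, absolutely almost simple $F$-group. We assume that $G$ is residually split, which can be achieved by enlarging $k$. Thus $G$ is the quasi-split group attached to a Dynkin diagram and a totally ramified separable extension $F'/F$ of degree $e\in\{1,2,3\}$. Write $O\subset O'$ for the rings of integers and $\sw$ for the Swan conductor of $F'/F$, i.e., the exponent of the different minus $e-1$. For a parahoric model $\calG$, let $\Gr_\calG=LG/L^+\calG$ be the quotient of the loop group by the jet group. We reserve the letter $\calI$ for an Iwahori model.

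A \emph{pointed cover} of degree $e$ over a ring $A$ is a continuous $A$-algebra map $A\pot{t}\to A\pot{u}$ sending $t$ to a unit multiple of $u^e$. The extension $O\subset O'$ is one over $k$. To each of its deformations $C$ we attach a flat deformation $\Gr_{\calI,C}$ of the ind-scheme $\Gr_\calI$.

\begin{theorem}\label{thm_main}
Let $A$ be an Artinian local ring with residue field $k$. Then $C\mapsto\Gr_{\calI,C}$ induces a bijection between isomorphism classes of deformations over $A$ of the pointed cover $O\subset O'$ and of the ind-scheme $\Gr_\calI$. In particular, the deformation functor of $\Gr_\calI$ is unobstructed, with hull
\[
W(k)\pot{x_1,\dots,x_n},\qquad n=\sw-\lceil \sw/e\rceil,
\]
and $\Gr_\calI$ is rigid if and only if $\sw\leq1$. If $G$ is split, then $\Gr_\calG$ is rigid for every parahoric $\calG$.
\end{theorem}

Here, a deformation is just a flat ind-scheme with the given special fiber, and rigid means that there is only one over each $A$. We do not ask that the loop group or the Schubert varieties deform along with it. That they do is part of the conclusion. So the affine Grassmannian of a split group is rigid in every characteristic, as is $\Gr_\calI$ for tame $G$, while wild groups have arbitrarily many moduli.

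We know of no earlier computation of these deformation functors. Related work in finite dimensions concerns Bott--Samelson varieties \cite{CKP15} and homogeneous spaces with non-reduced stabilizers \cite{Sot26}. The deformations of pointed covers are an elementary variant of those of wild group actions on a disk, studied by Bertin--M\'ezard \cite{BM00}.

Particular deformations, namely lifts to $W(k)$, have long been used to study Schubert varieties. They enter the normality proofs of Faltings \cite{Fal03} for split groups and of Pappas--Rapoport \cite{PR08} for tame ones. They come from group schemes over a two-dimensional base, on which the local models of Pappas--Zhu \cite{PZ13} also rest. Such group schemes were built for most wild groups in \cite{Lou23a,FHLR22}, but odd unitary groups with $p=2$ were left out. Louren\c{c}o \cite[Section 1]{Lou23b} doubted that a lift exists in that case, and proved normality for all simply connected groups by means of distribution algebras instead. Our second result shows that the lift exists as a smooth separated group scheme, and that it is a member of one universal family.

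\begin{theorem}\label{thm_lift}
For each type of $G$ and each facet, there is a smooth separated group scheme over $\Z[t,a_1,\dots,a_{e-1}]$ that specializes to the corresponding parahoric group for every totally ramified, generically separable extension of degree $e$ of complete discrete valuation rings. Every Schubert variety in $\Gr_\calG$ is the special fiber of a flat projective $W(k)$-scheme whose geometric generic fiber is the corresponding Kac--Moody Schubert variety.
\end{theorem}

We construct these groups from birational group laws, as is done in \cite{Lou23a}. The new point for odd unitary groups is to move the origin of the apartment by the logarithmic different, after which the root group lattices become independent of the ramification. A lattice description of their special parahorics over $2$-adic fields was given by Yang \cite{Yan24}. We do not prove, and do not need, that our group schemes are affine over the whole base.

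The proof of Theorem~\ref{thm_main} rests on computing the cohomology of the tangent sheaf of $\Gr_\calI$. The reducedness and normality theorems of \cite{Lou23b} allow us to do this on Schubert varieties. As in \cite{Dem77}, we filter by the line bundles of roots and push forward along $\bbP^1$-fibrations. If $e>1$, there are $e-1$ exceptional roots that can contribute to deformations. They mark Serre relations between the simple affine root groups which hold only up to an error term, and the error terms are the coefficients of an Eisenstein equation of $O'/O$.

For non-split groups, we classify deformations only at Iwahori level. Example~\ref{ex_triality} shows that the tangent cohomology can be larger at other levels.

\section{Affine Grassmannians}

Unless stated otherwise, $A$ is an Artinian local ring with maximal ideal $\frakm$ and residue field $k$. We write $k[\epsilon]$ for the dual numbers.

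\subsection{Pointed covers}\label{sec_covers}
An isomorphism of pointed covers is a compatible pair of continuous $A$-algebra isomorphisms respecting the ideals $(t)$ and $(u)$. We call a generator of $(u)$ a uniformizer. Over any ring $A$, a uniformizer $u$ determines a unique generator $t$ of $(t)$ and a unique tuple $a\in A\pot{t}^{e-1}$ such that
\begin{equation}\label{eq_eisenstein}
u^e=t(1+a_1u+\dots+a_{e-1}u^{e-1}).
\end{equation}
Conversely, every tuple $a$ defines a pointed cover $C_a$. We put $u_r=t^mu^j$ for $r=em+j$ with $0\leq j<e$.

Fix a uniformizer of $O'$, so that $O\subset O'$ is some $C_a$. Given $\xi\in O'$, the uniformizer $u(1+\epsilon\xi)$ of $O'[\epsilon]$ has a tuple of the form $a+\epsilon\,d\xi$. This defines a complex of $k$-vector spaces
\[
K=\big[\,K^0=O'\xrightarrow{\ d\ }K^1=O^{e-1}\,\big].
\]
By construction, $H^0(K)$ consists of the infinitesimal automorphisms of the pointed cover, and $H^1(K)$ of the classes of its first order deformations.

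\begin{lemma}\label{lem_covers}
Write $t=\phi(u)$ in $O'$ and choose a lift $\tilde\phi\in u^eW(k)\pot{u}$. Then
\[
t=\tilde\phi(u)\Big(1+\sum_{0<i<\sw,\ e\nmid i}x_iu^i\Big)
\]
is a miniversal deformation of the pointed cover. It has $\sw-\lceil\sw/e\rceil$ parameters.
\end{lemma}

\begin{proof}
Pointed covers clearly lift along surjections of Artinian rings. A first order deformation can be written as $t=\phi(u)(1+\epsilon f)$ with $f\in O'$. Changing $t$ adds an arbitrary element of $O$ to $f$. Changing $u$ adds an arbitrary multiple of $u\phi'/\phi$, which has valuation $\sw$. Hence $H^1(K)\simeq O'/(O+u^{\sw}O')$, and the indicated powers of $u$ form a basis.
\end{proof}

\subsection{Root groups}\label{sec_roots}
Let $B=\Z[t,a_1,\dots,a_{e-1}]$ and define $B'=B[u]$ by \eqref{eq_eisenstein}. The factor $1+a_1u+\dots+a_{e-1}u^{e-1}$ is a unit of $B'$, so $B'$ is a localization of $\Z[u,a_1,\dots,a_{e-1}]$ and hence regular. Let $B^\circ$ be obtained from $B$ by inverting $t$ and the discriminant of $B'$.

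Take a pinned, simply connected Chevalley group with a connected Dynkin diagram on which the symmetric group $S_e$ acts faithfully. Twisting by $B'$ yields a quasi-split group over $B^\circ$, which we again call $G$. Everything up to the end of Subsection~\ref{sec_groups} applies to its adjoint group as well. Let $\Phi$ be the relative root system, with simple roots $\alpha_1,\dots,\alpha_l$, and let $V$ be the dual real vector space. Put $B_\alpha=B$ for long roots and $B_\alpha=B'$ for the others. The maximal torus extends to $\calT=\prod_{i=1}^l\Res_{B_{\alpha_i}/B}\bbG_m$.

We parametrize the root groups by a Chevalley--Steinberg system, see \cite[4.1]{BT84}. If $\Phi$ is reduced, this gives isomorphisms $x_\alpha\colon\Res_{B_\alpha/B}\bbG_a\to U_\alpha$ over $B^\circ$.

If $\Phi$ is not reduced, then $G$ is odd unitary, $e=2$, and
\[
\Phi=\{\pm\varepsilon_i,\ \pm2\varepsilon_i,\ \pm\varepsilon_i\pm\varepsilon_j\},\qquad \alpha_i=\varepsilon_i-\varepsilon_{i+1}\ (i<l),\qquad\alpha_l=\varepsilon_l.
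\]
Denote the standard parametrizations by $x^0_\alpha$. For $\alpha=\pm\varepsilon_i$, the source of $x^0_\alpha$ is the group of pairs $(x,y)$ with $y+\bar y=x\bar x$, under the law $(x,y)(x',y')=(x+x',y+y'+\bar xx')$. Put
\[
\tau=(u-\bar u)/u,\qquad q(x,z)=x\bar x+\bar uz,
\]
where $x$ is a point of $\Res_{B'/B}\bbG_a$ and $z$ is a point of $\bbG_a$. Over $B^\circ$, the elements of trace $x\bar x$ are exactly the $\tau^{-1}q(x,z)$. We may thus reparametrize the root groups by
\begin{equation}\label{eq_param}
\begin{aligned}
x_{\varepsilon_i}(x,z)&=x^0_{\varepsilon_i}(x,\tau^{-1}q(x,z)),&
x_{-\varepsilon_i}(x,z)&=x^0_{-\varepsilon_i}(\tau x,\bar\tau q(x,z)),\\
x_{\varepsilon_i-\varepsilon_j}(x)&=x^0_{\varepsilon_i-\varepsilon_j}(x),&
x_{\pm(\varepsilon_i+\varepsilon_j)}(x)&=x^0_{\pm(\varepsilon_i+\varepsilon_j)}(\tau^{\mp1}x).
\end{aligned}
\end{equation}
We regard $z$ as the parameter of the long root $\pm2\varepsilon_i$.

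Next, we label the monomials in the parameters by \emph{affine roots} $\alpha+r\delta$, viewed as functions on $V$ with $\delta=1$. If $\alpha$ is not long, the monomial $u_r$ gets the label $\alpha+r\delta$. If $\alpha$ is long, the monomial $t^m$ gets the label $\alpha+em\delta$ for reduced $\Phi$, and $\alpha+(2m+1)\delta$ otherwise.

For $\bx\in V$ and a non-divisible root $\alpha$, consider the monomials in the parameters of $U_\alpha$ whose labels are non-negative at $\bx$. They span a free $B$-module, and we let $\calU_{\alpha,\bx}$ be the associated affine space. Fixing an order on the roots, we put
\[
\calC_\bx=\prod_{\alpha<0}\calU_{\alpha,\bx}\times\calT\times\prod_{\alpha>0}\calU_{\alpha,\bx}.
\]
This is a smooth affine $B$-scheme with geometrically irreducible fibers and a unit section. Over $B^\circ$ it is the big cell of $G$.

\begin{lemma}\label{lem_dvr}
Let $R$ be a strictly henselian discrete valuation ring over $B$ whose fraction field lies over $B^\circ$. Assume that $t$ is a uniformizer of $R$, or that $R$ is the strict henselization of $B$ at a prime of height $1$. Then $\calC_\bx\otimes R$ is the big cell of a parahoric model of $G$. In the first case, $V$ is identified with the standard apartment in such a way that this is the parahoric of $\bx$.
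\end{lemma}

\begin{proof}
The ring $R'=B'\otimes R$ is normal, so $\calT\otimes R$ is the connected N\'eron model of the torus. The big cell of a parahoric is the product of this model with smooth affine models of the root groups, and those are determined by their $R$-points, see \cite[1.7, 4.3, 4.6]{BT84}. So we only have to compare points.

Suppose first that $R'$ is a discrete valuation ring, with normalized valuation $v$. The Chevalley--Steinberg valuation of \cite[4.2.2]{BT84} sends a root group element with standard parameter $x$ to $v(x)$, and one with standard parameter $(x,y)$ to $v(y)/2$. If $\Phi$ is reduced, we take it as the origin of the apartment. Otherwise, we translate it by the vector on which every $\varepsilon_i$ has the value $v(\tau)/2$. By \eqref{eq_param}, the resulting valuation is
\[
x_\alpha(x)\mapsto v(x),\qquad x_\alpha(x,z)\mapsto v(q(x,z))/2.
\]
If $t$ is a uniformizer, then $v(u)=1$ and $v(q(x,z))=\min(2v(x),v(z)+1)$ by parity. Hence $\calU_{\alpha,\bx}(R)$ is the filtration subgroup attached to $\bx$. If $t$ is a unit, then $q(x,z)\in R'$ if and only if $x\in R'$ and $z\in R$, as $1,\bar u$ is a basis of $R'$. In this case we get the filtration subgroups attached to the origin.

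If $R'$ is \'etale over $R$ and $t$ is a unit, we have the big cell of a reductive model. The only case left is that $e=3$, $t$ is a unit, and $R'$ is the product of $R$ and a ramified quadratic extension. Then $G$ has type ${}^2D_4$ over the fraction field of $R$. Each $\Res_{R'/R}\bbG_a$ is a product of two root group models for its Chevalley--Steinberg valuation, and the claim follows again.
\end{proof}

\subsection{Universal parahorics}\label{sec_groups}
We use two theorems of Weil, in the form given in \cite[4.4/1, 6.6/1]{BLR90}. First, a relative birational group law on a smooth, separated, faithfully flat scheme of finite presentation comes from a unique smooth separated group scheme. Second, over a normal noetherian base, a relative rational map from a smooth scheme to a smooth separated group scheme is a morphism once it is defined in codimension $1$.

\begin{proposition}\label{prop_universal}
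There is a unique smooth separated $B$-group $\calG_\bx$ with connected fibers that extends $G$ and contains $\calC_\bx$ as an open subscheme. Its base change to any $R$ as in Lemma~\ref{lem_dvr} is the parahoric described there. If $\bx$ lies in an open alcove, then $\calC_\bx$ contains the entire fiber of $\calG_\bx$ over $t=0$.
\end{proposition}

\begin{proof}
Consider the rational maps $\calC_\bx\times_B\calC_\bx\dashrightarrow\calC_\bx$ given by $gg'$, $g^{-1}g'$ and $gg'^{-1}$. The source is regular and the target is affine, so each map is undefined exactly along a divisor. If this divisor met the unit section, it would do so over a prime of $B$ of height at most $1$. Lemma~\ref{lem_dvr} excludes this.

Hence the shear maps $(g,g')\mapsto(g,gg')$ and $(g,g')\mapsto(gg',g')$ are isomorphisms between neighborhoods of the unit section. These neighborhoods are fiberwise dense, so we have a birational group law over $B$. Let $\calG_\bx$ be its solution. By uniqueness, it equals $G$ over $B^\circ$ and the stated parahoric over each $R$.

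The map $\calC_\bx\dashrightarrow\calG_\bx$ is defined and \'etale in codimension $1$. It is therefore a morphism whose Jacobian is a unit. Being birational and separated, it is an open immersion.

As $\calC_\bx$ is affine, its complement is a divisor $D$, which contains no fiber. If $D$ met the locus $t=0$, it would therefore do so over the generic point of $B/t$. But the special fiber of an Iwahori group coincides with its big cell.
\end{proof}

This proves the first assertion of Theorem~\ref{thm_lift}, because every Eisenstein equation has the form \eqref{eq_eisenstein}. Write $\calI$ for the group attached to the fundamental alcove. If $\bx$ lies in the closure of that alcove, the evident map of big cells extends to a homomorphism $\calI\to\calG_\bx$ by Weil's extension theorem. The same holds for the map from $\calG_\bx$ to its adjoint version.

For any ring $A$ and $a\in A\pot{t}^{e-1}$, we get a jet group $L^+\calI_a$ over $A$, with $R$-points $\calC_\bx(R\pot{t})$ for $\bx$ in the alcove. It depends only on the pointed cover $C_a$. Indeed, let $\tilde u$ be another uniformizer. For reduced $\Phi$, the lattices do not change. Otherwise, write $\tilde u=c_0+c_1u$ with $c_0\in tA\pot{t}$ and $c_1\in A\pot{t}^\times$. Then $\tau$ is multiplied by the unit $c_1u/\tilde u$, and the parameters $(x,\tilde z)$ of $U_{\varepsilon_i}$ for $\tilde u$ correspond to the parameters $(x,z)$ for $u$ given by
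\begin{equation}\label{eq_change}
z=-\frac{c_0\,x\bar x+N(\tilde u)\,\tilde z}{c_1t},
\end{equation}
where $N$ is the norm. For $-\varepsilon_i$, one further multiplies $x$ by $c_1u/\tilde u$ and $z$ by its norm. These formulas are integral. They define a group isomorphism, as it suffices to check this in the universal case and after inverting $t$ and the discriminant.

\subsection{Flat families}
From now on, $G$ is simply connected and $\calG=\calG_\bx$, with $\bx$ in the closed fundamental alcove. We use the same letters for their base changes to $F$ and $O$. The following known results are our geometric input.

\begin{theorem}[{\cite[Theorems 2.6 and 2.9, Proposition 2.8]{Lou23b}}]\label{thm_input}
The ind-scheme $\Gr_\calG$ is reduced, so it is the colimit of its Schubert varieties. These are normal, and their Demazure resolutions $\pi$ satisfy $R\pi_*\calO=\calO$.
\end{theorem}

See \cite{Fal03,PR08,FHLR22} for the earlier cases, and \cite{CL25} for a uniform treatment of the singularities. In particular, $R\Gamma(\Gr_{\calG,\leq w},\calO)=k$.

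\begin{definition}
A deformation of $\Gr_\calG$ over $A$ is a colimit $Y$ of a sequence of flat finite type $A$-schemes along closed immersions, together with an isomorphism $Y_k\simeq\Gr_\calG$.
\end{definition}

\begin{lemma}\label{lem_iso}
Let $Y$ be a deformation and let $Y\to Z$ be a map to a sequential ind-scheme of ind-finite type over $A$. If $Y_k\to Z_k$ is an isomorphism, then so is $Y\to Z$.
\end{lemma}

\begin{proof}
By Nakayama's lemma, we can choose presentations with $Y_n$ flat and closed in $Z_n$, say with ideal $\calJ_n$. By flatness, $\calJ_n/\frakm\calJ_n$ is the ideal of $Y_{n,k}$ in $Z_{n,k}$. These ideals form a pro-zero system by assumption. As $\frakm$ is nilpotent, so do the $\calJ_n$.
\end{proof}

Let $C=C_a$ be a deformation of $O\subset O'$ over $A$. The map $B\to A\rpot{t}$ factors through $B^\circ$, and $\calG\otimes A\pot{t}$ is affine because its reduction is. So we have a loop group $LG_C$ with a closed subgroup $L^+\calG_C$, and we let $\Gr_{\calG,C}$ be the \'etale quotient.

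We also have Demazure schemes, both over $A$ and for a lift $C$ of the cover to $W(k)$. Indeed, let $\calG$ belong to a wall of the alcove. The big cells show that $L^+\calI_C\to L^+\calG_C$ is an immersion whose image contains a congruence subgroup. It is closed: over $W(k)$, the special fiber of its closure is a subgroup with reduced neutral component $L^+\calI$, and this group is its own normalizer in $L^+\calG$. The quotient is therefore smooth and separated with fibers $\bbP^1$, so it is a projective line. The twisted product $Z_C$ of these quotients along a word is an iterated $\bbP^1$-bundle.

\begin{proposition}\label{prop_family}
The sheaf $\Gr_{\calG,C}$ is a formally smooth deformation of $\Gr_\calG$.
\end{proposition}

\begin{proof}
Put $P=L^+\calG_C$. Choose a finitely generated subcomodule that generates the coordinate ring of $\calG\otimes A\pot{t}$. Bounding the pole orders of its elements exhausts $LG_C$ by right $P$-stable affine schemes $E$. Each $E_k$ is a $P_k$-torsor over a finite type closed subscheme $Q_k\subset\Gr_\calG$.

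Working \'etale locally on $Q_k$, we may assume that $Q_k$ is affine and that there is an equivariant map $E_k\to P_k$. As $P$ is formally smooth, this map lifts step by step to $E$. The obstructions to keeping it equivariant lie in the first cohomology of $Q_k$ with values in limits of surjective systems of quasi-coherent sheaves, so they vanish. Thus $E/P$ is a nilpotent thickening of $Q_k$, hence a finite type $A$-scheme. So $\Gr_{\calG,C}$ is an ind-scheme. It is formally smooth because $LG_C$ is.

Let $\pi\colon Z_C\to\Gr_{\calG,C}$ be the map attached to a reduced word for a minimal coset representative $w$. By Theorem~\ref{thm_input}, $R\pi_*\calO\otimes^L_Ak$ is the structure sheaf of $\Gr_{\calG,\leq w}$. Hence $\pi_*\calO$ is $A$-flat, and by Nakayama's lemma it is the structure sheaf of the schematic image of $\pi$. Choose a sequence of such words, each ending with the previous one, such that the elements $w$ are cofinal in the Bruhat order. The images are nested and their colimit is a deformation of $\Gr_\calG$. It equals $\Gr_{\calG,C}$ by Lemma~\ref{lem_iso}.
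\end{proof}

\begin{proof}[End of the proof of Theorem~\ref{thm_lift}]
Lift the pointed cover to $C$ over $W(k)$, and let $Z_C$ lift a Demazure resolution of $\Gr_{\calG,\leq w}$. By Proposition~\ref{prop_universal}, its geometric generic fiber is the Demazure variety of the same word for a twisted loop group in characteristic $0$. The Schubert varieties of that group are those of a Kac--Moody group, see \cite[Section 9]{PR08}.

The pullback of an ample line bundle on $\Gr_\calG$ extends to a line bundle $\calL$ on $Z_C$. After passing to a power, Theorem~\ref{thm_input} gives $H^1(Z_{C,k},\calL^m)=0$ for all $m\geq0$. Hence $\operatorname{Proj}\bigoplus_mH^0(Z_C,\calL^m)$ is flat and projective over $W(k)$, with special fiber $\Gr_{\calG,\leq w}$.

A line bundle on a Demazure variety is determined by its degrees on the curves indexed by the letters of the word. For $\calL$, the degree depends only on the simple reflection. It is zero on those fixing $\bx$ and positive on the others. By \cite[Proposition 10.1]{PR08}, the geometric generic fiber of $\calL$ is therefore pulled back from an ample line bundle on the Schubert variety in characteristic $0$. That variety is normal, so it is the geometric generic fiber of our scheme.
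\end{proof}

\section{Deformations}

Put $X=\Gr_\calI$ and $I^\spc=L^+\calI$. The calculations are simplest for the adjoint version of $I^\spc$, which we call $I$. We write $\fraki=\Lie I$ and $I=U\rtimes S$, where $U$ is pro-unipotent and $S=\bbG_m^l$ is the torus of constants. The goal of this section is to identify the cohomology of $\fraki$ on $X$ with the complex $K$, and to deduce Theorem~\ref{thm_main}.

\subsection{Preparations}\label{sec_prep}
A rational $I^\spc$-module $M$ defines a quasi-coherent sheaf on every closed subscheme of $X$. We put
\[
R\Gamma(X,M)=R\!\varprojlim_wR\Gamma(X_{\leq w},M).
\]
By Theorem~\ref{thm_input}, any presentation of $X$ gives the same result, and $R\Gamma(X,k)=k$. We extend the definition to modules such as $\fraki$ by passing to the derived limit over finite-dimensional quotients. Flat descent along $LG\to X$ yields a natural map from the Hochschild complex of $I^\spc$, and hence from that of $I$, to $R\Gamma(X,M)$.

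The simple affine roots are $\psi_i=\alpha_i$ for $1\leq i\leq l$ and $\psi_0=\alpha_0+\delta$. Here, $-\alpha_0$ is the highest short root if $e>1$ and $\Phi$ is reduced, and the highest root otherwise. Write $k_\lambda$ for the character of weight $\lambda$. The coefficient of the monomial labeled $\psi_i$ is a homomorphism $y_i\colon U\to\bbG_a$, and it defines a class in $H^1(I,k_{\alpha_i})$.

A proper subset $J\subset\{0,\dots,l\}$ gives a parahoric with reductive quotient $L_J$. The image of $I$ is a Borel subgroup $B_J\subset L_J$, and $X_J=L_J/B_J$ is a Schubert variety in $X$. We will use the spectral sequence
\begin{equation}\label{eq_ss}
H^i(L_J,H^j(X_J,k_\lambda))\Rightarrow H^{i+j}(B_J,k_\lambda)
\end{equation}
of \cite[I.4.5]{Jan03}. For instance, it shows that $y_i$ is non-zero on the line $X_{\{i\}}$.

If $e>1$, we define \emph{exceptional} weights $\tilde\beta_j$ for $0<j<e$, and denote their linear parts by $\beta_j$. If $\Phi$ is not reduced, we put $\tilde\beta_1=2\psi_l$. If $\Phi$ is reduced, we put
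\[
\tilde\beta_j=(e-j)\psi_0+j\alpha',
\]
where $\alpha'$ is the unique short simple root for which the $\beta_j$ are long roots. Explicitly, $\alpha'$ is the only short simple root in types $B_l$ and $G_2$, it is $\varepsilon_1-\varepsilon_2$ in type $C_l$, and it is the short simple root orthogonal to $\alpha_0$ in type $F_4$.

\begin{lemma}\label{lem_roots}
Let $\lambda\in\Phi$.
\begin{enumerate}
\item If $\lambda=\alpha_i$ with $0\leq i\leq l$, then $R\Gamma(X,k_\lambda)=k[-1]$, generated by $y_i$.
\item If $\lambda=\beta_j$ and $\Phi$ is reduced, then $R\Gamma(X,k_\lambda)=k[-2]$.
\item If $\lambda=\beta_1$ and $\Phi$ is not reduced, then the cohomology of $k_\lambda$ lies in degrees $1$ and $2$ and has Euler characteristic $0$. Moreover, $H^2$ is spanned by $y_l\cup y_l$.
\item In all other cases, $k_\lambda$ is acyclic, i.e., $R\Gamma(X,k_\lambda)=0$.
\end{enumerate}
\end{lemma}

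\begin{proof}
The $\alpha_i$ span the dual of $V$ and satisfy a relation with positive coefficients. So there is an $i$ with $n=\langle\lambda,\alpha_i^\vee\rangle>0$. The line bundle $k_\lambda$ has degree $-n$ on the fibers of the $i$-th $\bbP^1$-fibration of $X$, and the Schubert varieties that are unions of such fibers are cofinal. Pushing forward and pulling back, we obtain
\begin{equation}\label{eq_rule}
R\Gamma(X,k_\lambda)=R\Gamma(X,N)[-1],
\end{equation}
where $N$ has the weights $\lambda-\alpha_i,\dots,\lambda-(n-1)\alpha_i$. This gives (1), and acyclicity whenever $n=1$. For a short root $\lambda$ we have $n=1$ or $\lambda=\alpha_i$, so short roots are settled. The same applies to all roots in the simply laced case.

Let $\Phi$ be reduced and let $\lambda$ be long and different from all the $\alpha_i$. If $n>1$, then $\alpha_i$ is short, and so is the root $\mu=\lambda-(n-1)\alpha_i$. For $n=3$, the other weight of $N$ pairs to $1$ with $\alpha_i^\vee$ and is acyclic. So $R\Gamma(X,k_\lambda)$ is $k[-2]$ if $\mu$ is one of $\alpha_0,\dots,\alpha_l$, and it is $0$ otherwise. If $n=2$, the short roots $\alpha_i$ and $\mu$ are orthogonal with sum $\lambda$. If $n=3$, they are distinct short roots of $G_2$. In neither case can both lie among $\alpha_1,\dots,\alpha_l$. So non-vanishing forces $\alpha_0$ to be short and $\lambda$ to be exceptional. Conversely, $\beta_j$ has the required form. This gives (2), and (4) for reduced $\Phi$.

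Now let $\Phi$ be non-reduced, so that $\alpha_0=-2\varepsilon_1$. Let $\lambda$ be different from all the $\alpha_i$, and suppose that $n>1$. If $\lambda$ has middle length, then $i=l$, $n=2$, and $\lambda-\alpha_l=\pm\varepsilon_m$ with $m<l$, which is acyclic. If $\lambda$ is long and not $2\alpha_l$, then $0<i<l$, $n=2$, and $\lambda-\alpha_i=\pm(\varepsilon_i+\varepsilon_{i+1})$, which is acyclic by the previous case.

It remains to treat $\lambda=2\alpha$ with $\alpha=\alpha_l$. Here $N$ has weights $\alpha,0,-\alpha$, which gives the first sentence of (3). Let $0\to k_\alpha\to E\to k\to0$ be the extension defined by $y_l$. It restricts to $\calO(-1)^2$ on the fibers of the $l$-th fibration. So $E$ is acyclic and $E\otimes E^\vee$ is a pullback along that fibration. Since $E\simeq E^\vee\otimes k_\alpha$, we get
\[
H^2(X,E\otimes k_\alpha)=H^2(X,E\otimes E)=H^1(X,E\otimes E^\vee)=H^1(X,E\otimes k_{-\alpha})=0.
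\]
The last group vanishes because the weights are $0$ and $-\alpha$. Hence the cup product with $y_l$ maps $H^1(X,k_\alpha)$ onto $H^2(X,k_{2\alpha})$.
\end{proof}

\subsection{The Kodaira--Spencer map}\label{sec_ks}
Let $I_a$ be the adjoint jet group attached to a tuple $a$ over any ring. The coefficients of the monomials in the root group and torus parameters identify all the $I_a$ with one scheme, so that only the group law depends on $a$.

Return to the tuple $a$ of $O'/O$, and let $\eta\in K^1$. Let $\sigma\colon I_{k[\epsilon]}\to I_{a+\epsilon\eta}$ be the identity in these coordinates. The formula
\[
\sigma(g)\sigma(g')=(1+\epsilon\,c_\eta(g,g'))\,\sigma(gg')
\]
defines a $2$-cocycle $c_\eta$ of $I$ with values in $\fraki$. For $\xi\in K^0$, the uniformizer $u(1+\epsilon\xi)$ induces an isomorphism $I_{a+\epsilon d\xi}\to I_{k[\epsilon]}$. Its composite with $\sigma$ has the form $g\mapsto(1+\epsilon\,b_\xi(g))g$, and the coboundary of $b_\xi$ is $c_{d\xi}$. Thus $b$ and $c$ define a map from $K[-1]$ to the Hochschild complex, and hence a map
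\[
\kappa\colon K[-1]\to R\Gamma(X,\fraki).
\]

\begin{theorem}\label{thm_ks}
The map $\kappa$ is a quasi-isomorphism.
\end{theorem}

We prove this by filtering both sides. Give each root group coordinate its affine root as weight, and give the coefficient of $u_r$ in a torus parameter the weight $r\delta$. The basis vectors of $\fraki$ dual to the coordinates inherit these weights. The coefficient of $t^m$ in $a_j$ gets the weight $(em+j)\delta$. Accordingly, we give $u_r\in K^0$ the degree $r$, and the element $t^m$ of the $j$-th factor of $K^1$ the degree $em+j$.

The group law of $I_a$ and the changes of uniformizer are given by polynomials in the coordinates, the coefficients of $a$ and those of the new uniformizer, where only leading coefficients of units are inverted. These polynomials are homogeneous for our weights. Indeed, they are compatible with conjugation by $S$ and with the substitutions $(u,t)\mapsto(\mu u,\mu^et)$. Differentiating, we find:
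\begin{itemize}
\item[$(*)$] If $\xi$ or $\eta$ is a monomial of degree $r$, then the components of weight $\gamma+r\delta$ of $b_\xi$ or $c_\eta$ are homogeneous of weight $\gamma$ in the coordinates of the arguments and the coefficients of $a$.
\end{itemize}
Left and right multiplication by $S$ commute with $\sigma$ and with changes of uniformizer. So $b_\xi$ and $c_\eta$ come from $S$-equivariant cochains on $U$, and they vanish if an argument lies in $S$.

Define the height of weights additively, with every $\psi_i$ of height $1$. The height $h$ of $\delta$ satisfies $h>e$. Every coordinate on $U$ has positive height, and those of height $1$ are the $y_i$. Let $\fraki^{\geq n}$ be the closed span of the basis vectors of height at least $n$. By homogeneity, it is a submodule, and $U$ acts trivially on $\fraki^{\geq n}/\fraki^{\geq n+1}$. For $r\geq0$, we put
\[
M_r=\fraki^{\geq rh}/\fraki^{\geq(r+1)h}.
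\]
We write $M_r^{\geq n}$ for the image of $\fraki^{\geq rh+n}$ in $M_r$, and $\gr^nM_r$ for the successive quotients.

Filter $K$ by degree, with graded pieces $K_r$. The differential respects this filtration, again by homogeneity. We have $\dim K^0_r=1$, while $\dim K_r^1$ is $0$ if $e\mid r$ and $1$ otherwise. By $(*)$, the map $\kappa$ is filtered and induces maps
\[
\kappa_r\colon K_r[-1]\to R\Gamma(X,M_r).
\]
The coefficients of $a$ have height at least $h$, so they do not occur in the cochains defining $\kappa_r$.

\begin{lemma}\label{lem_euler}
The complex $R\Gamma(X,M_r)$ has finite-dimensional cohomology, concentrated in degrees $1$ and $2$, and the same Euler characteristic as $K_r[-1]$. Moreover, $H^0(X,M_r/M_r^{\geq2})=0$.
\end{lemma}

\begin{proof}
We list the weights of $M_r$ that can contribute according to Lemma~\ref{lem_roots}. The zero weight space $\frakt_r$ lies in $\gr^0$. The root $\alpha_i$ occurs, in $\gr^1$, exactly when $\psi_i+r\delta$ is an affine root, i.e., when $\alpha_i$ is not long or $e\mid r$. The root $\beta_j$ occurs, in $\gr^e$, exactly when $r\equiv j\bmod e$.

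The $i$-th factor of the adjoint torus scales the parameter of $\alpha_i$ and centralizes the other simple root groups of $G$. Hence the boundary map
\begin{equation}\label{eq_boundary}
\frakt_r=H^0(X,\gr^0M_r)\longrightarrow H^1(X,\gr^1M_r)=\bigoplus_{\psi_i+r\delta\text{ a root}}k\,y_i
\end{equation}
becomes bijective after projecting to the summands with $i\geq1$. This gives both vanishing statements for $H^0$.

The remaining contributions to the Euler characteristic are as follows. If $e\mid r$, there is only $\alpha_0$, and we get $-1$. If $e\nmid r$ and $\Phi$ is reduced, there are $\alpha_0$ and one $\beta_j$, and we get $0$. If $e\nmid r$ and $\Phi$ is not reduced, there is only $\beta_1$, and we get $0$.
\end{proof}

\begin{lemma}\label{lem_inj}
The map $H^0(K_r)\to H^1(X,M_r)$ is injective.
\end{lemma}

\begin{proof}
Suppose that $\xi=u_r$ is closed in $K_r$, so that $b=b_\xi$ is a cocycle with values in $M_r$. By $(*)$, it takes values in $M_r^{\geq1}$, and its image in $\gr^1$ has the form $\sum\mu_iy_i$. We read off the $\mu_i$ on the root groups, using \eqref{eq_change} if $\Phi$ is not reduced. For $i\geq1$, the monomial labeled $\psi_i$ is $1$, and we get $\mu_i=0$.

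If $\Phi$ is reduced, the monomial labeled $\psi_0$ is $u$. It is multiplied by $1+\epsilon u_r$, so $\mu_0=1$. If $\Phi$ is not reduced and $r$ is even, then $x_{-\varepsilon_1}(0,z)=x^0_{-\varepsilon_1}(0,(\bar u-u)z)$, and $\bar u-u$ is multiplied by $1+\epsilon u_r$. So again $\mu_0=1$. In both cases $b$ is non-zero in the cokernel of \eqref{eq_boundary}, and hence in $H^1(X,M_r)$.

Finally, let $\Phi$ be non-reduced and $r=2m+1$. Then $\psi_0+r\delta$ is not a root, so $b$ takes values in $M_r^{\geq2}$. In \eqref{eq_change} we have $c_0=\epsilon t^{m+1}$, so the $\beta_1$-component of $b$ is the function $-y_l^2$. It is a cocycle, which forces $p=2$. Its class is non-zero on $X_{\{l\}}$, because Frobenius is injective on $H^1(\bbP^1,\calO(-2))$. Thus $b\neq0$ in $H^1(X,M_r^{\geq2})$. This group injects into $H^1(X,M_r)$ by the last assertion of Lemma~\ref{lem_euler}.
\end{proof}

\begin{lemma}\label{lem_surj}
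The map $H^1(K_r)\to H^2(X,M_r)$ is surjective.
\end{lemma}

\begin{proof}
If $e\mid r$, the target vanishes. Otherwise, write $r=em+j$ with $0<j<e$, let $\eta$ be the monomial of degree $r$, and regard $c=c_\eta$ as a cocycle with values in $M_r$. It vanishes when either argument is $1$, so by $(*)$ it takes values in $M_r^{\geq2}$.

Only the weight $\beta_j$ contributes to $H^2$. It is therefore enough to show that $c$ is cohomologous to a cocycle with values in $M_r^{\geq e}$ whose $\beta_j$-component spans $H^2(X,k_{\beta_j})$.

Suppose that $\Phi$ is not reduced. We have $\Tr(u)=ta_1$ and $N(u)=-t$, so $\tau-2=a_1\bar u$. For constants $x$ and $x'$, formula \eqref{eq_param} now gives
\[
x_{\alpha_l}(x,0)\,x_{\alpha_l}(x',0)=x_{\alpha_l}(x+x',\,a_1xx').
\]
Thus the $\beta_1$-component of $c$ is $y_l\cup y_l$, and we conclude by Lemma~\ref{lem_roots}(3).

Suppose from now on that $\Phi$ is reduced. For constants $x$ and $x'$, we have
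\begin{equation}\label{eq_serre}
[x_{\alpha_0}(xu),x_{\alpha'}(x')]=g\prod_{i=1}^{e-1}x_{\beta_i}(\pm x^{e-i}x'^{\,i}\,ta_i),
\end{equation}
where $g=1$ if $e=2$, and $g\in U_{\alpha_0+\alpha'}$ if $e=3$. This comes from the simply laced commutator relations over a splitting field. If $e=2$, each absolute root over $\alpha_0$ can be added to exactly one over $\alpha'$, and the two contributions sum to $\pm xx'\Tr(u)$. If $e=3$, number the absolute roots over $\alpha_0$ and $\alpha'$ equivariantly as $\rho_1,\rho_2,\rho_3$ and $\rho'_1,\rho'_2,\rho'_3$. Then $\beta_1=\rho_1+\rho_2+\rho'_3$ and $\beta_2=\rho_1+\rho'_2+\rho'_3$, and each has three such expressions, permuted by $S_3$. Their coefficients are therefore, up to sign, the second and the first elementary symmetric function of the conjugates of $u$. By \eqref{eq_eisenstein}, these are $-ta_1$ and $ta_2$.

We will modify $c$ by replacing $\sigma$ with $(1+\epsilon f)\sigma$, where $f$ is a polynomial on $U$ of some weight $\gamma$, times the basis vector of weight $\gamma+r\delta$. This changes $c$ by a coboundary and preserves $(*)$. If $\gamma$ is a sum of simple affine roots in a proper subset $J$, then polynomials of weight $\gamma$ factor through the unipotent radical of $B_J$. Also, the cohomology of $B_J$ is computed by $S$-equivariant cochains on that radical.

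If $e=3$, consider first the image of $c$ in $\gr^2$. Its components have weights $\gamma+r\delta$, where $\gamma$ is the sum of two adjacent simple affine roots. Such a component is inflated from $B_J$, where $J$ consists of those two. Since $\gamma$ pairs to $1$ with one of their coroots, $k_\gamma$ is acyclic on $X_J$. By \eqref{eq_ss}, the component is a coboundary, and we remove it as above.

So, for either value of $e$, we may assume that $c$ takes values in $M_r^{\geq e}$. Now let $J$ consist of the indices of $\psi_0$ and $\alpha'$. The $\beta_j$-component of $c$ is inflated from a class $\bar c\in H^2(B_J,k_{\beta_j})$. We claim that $\bar c\neq0$.

Otherwise, we could remove that component as well. Then $\sigma$ would be a homomorphism modulo $1+\epsilon N$, where $N\subset\fraki^{\geq rh+e}$ is the submodule on which the coordinate of weight $\tilde\beta_j+r\delta$ vanishes. For reasons of weight, the modified $\sigma$ still preserves the root group of $\alpha_0+\alpha'$. It is also still the identity in coordinates on the root groups of $\alpha_0$, $\alpha'$ and the $\beta_i$; here we use that $\tilde\beta_j$ is not an affine root. Apply $\sigma$ to \eqref{eq_serre} and compare with the same relation for $a+\epsilon\eta$. The left sides agree modulo $1+\epsilon N$. On the right sides, the parameters of $\beta_j$ differ by $\pm\epsilon x^{e-j}x'^{\,j}t^{m+1}$. The monomial $t^{m+1}$ has the label $\tilde\beta_j+r\delta$, so this is a contradiction.

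The argument for Lemma~\ref{lem_roots}(2) also shows that the cohomology of $k_{\beta_j}$ on $X_J$ lies in degree $2$. By \eqref{eq_ss}, the class $\bar c$ is non-zero in $H^2(X_J,k_{\beta_j})$. Hence the $\beta_j$-component of $c$ is non-zero in $H^2(X,k_{\beta_j})$, which is one-dimensional.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_ks}]
Lemma~\ref{lem_euler} gives
\[
\dim H^1(X,M_r)-\dim H^0(K_r)=\dim H^2(X,M_r)-\dim H^1(K_r).
\]
The left side is non-negative by Lemma~\ref{lem_inj}, and the right side is non-positive by Lemma~\ref{lem_surj}. So both vanish, and every $\kappa_r$ is a quasi-isomorphism. Both sides of $\kappa$ are complete for their filtrations, so the theorem follows.
\end{proof}

\subsection{Proof of the classification}
Let $\frakg=\Lie LG$ and $\fraki^\spc=\Lie I^\spc$, so that the tangent sheaf $T$ of $X$ is attached to $\frakg/\fraki^\spc$. The jet group $L^+\calT_\ad$ of the adjoint torus acts on $LG$ and preserves $I^\spc$. Hence $LG\rtimes L^+\calT_\ad$ acts on $X$. We write $\frakt^\spc$ and $\frakt^\ad$ for the Lie algebras of the jet groups of the two tori.

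Since $F'/F$ is \'etale, the loop group of $a+\epsilon\eta$ is canonically $LG_{k[\epsilon]}$. Inside it, the point of $I^\spc_{a+\epsilon\eta}$ with the same coordinates as $g\in I^\spc$ has the form $(1+\epsilon\nu_\eta(g))g$. The coboundary of $\nu_\eta\colon I^\spc\to\frakg$ is the simply connected analogue of $c_\eta$. In particular, $\nu_\eta$ is a cocycle modulo $\fraki^\spc$.

\begin{corollary}\label{cor_tangent}
The map $\eta\mapsto\nu_\eta$ induces an isomorphism $H^1(K)\simeq H^1(X,T)$, and $H^i(X,T)=0$ for $i\geq2$. Every vector field on $X$ is a sum of vector fields induced by $\frakg$, $\frakt^\ad$ and $H^0(K)$.
\end{corollary}

\begin{proof}
Let $\tilde\frakg$ and $\tilde\fraki$ be the Lie algebras of $LG\rtimes L^+\calT_\ad$ and $I^\spc\rtimes L^+\calT_\ad$. We have exact sequences of $I^\spc$-modules
\[
0\to\tilde\fraki\to\tilde\frakg\to\frakg/\fraki^\spc\to0,\qquad 0\to\frakt^\spc\to\tilde\fraki\to\fraki\to0,
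\]
where $\frakt^\spc$ is embedded antidiagonally and carries the trivial action. The action on $\tilde\frakg$ extends to $LG$, so the associated sheaf is $\tilde\frakg\,\widehat\otimes\,\calO$. By Theorem~\ref{thm_input}, we get $R\Gamma(X,\tilde\frakg)=\tilde\frakg$, and likewise for $\frakt^\spc$. Hence $H^i(X,T)\simeq H^{i+1}(X,\fraki)$ for $i\geq1$, and there is an exact sequence
\[
\tilde\frakg\to H^0(X,T)\to H^1(X,\fraki)\to0.
\]
The homomorphism $I^\spc\to I$ deforms with the cover and is functorial in it. So, up to sign, these boundary maps send $\nu_\eta$ to the class of $c_\eta$, and the vector field of $\xi\in H^0(K)$ to the class of $b_\xi$. We conclude by Theorem~\ref{thm_ks}.
\end{proof}

Write $X_C=\Gr_{\calI,C}$. We call an automorphism of this deformation \emph{inner} if it comes from an $A$-point of $LG_C\rtimes L^+\calT_{\ad,C}$ that is trivial modulo $\frakm$. By formal smoothness, inner automorphisms lift along surjections of Artinian rings.

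\begin{proposition}\label{prop_classification}
Every deformation of $X$ over $A$ is isomorphic to some $X_C$. Every isomorphism of deformations $X_{C_1}\to X_{C_2}$ is the composite of an inner automorphism and the map induced by an isomorphism of deformations $C_1\simeq C_2$.
\end{proposition}

\begin{proof}
We argue by induction on the length of $A$. Let $\epsilon\in A$ be non-zero with $\epsilon\in\frakm$ and $\frakm\epsilon=0$. Assume the proposition for $\bar A=A/\epsilon$, and denote reduction to $\bar A$ by a bar.

Let $Y=\varinjlim Y_n$ be a deformation over $A$, let $C=C_a$ be a deformation of the cover over $A$, and let $\bar f\colon\bar Y\to X_{\bar C}$ be an isomorphism of deformations. The schemes $Y_n$ are flat and $X_C$ is formally smooth. So the local lifts of $\bar f$ form a compatible system of $T$-torsors on the $Y_{n,k}$. It has a class
\[
o(Y,a,\bar f)\in H^1(X,T),
\]
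which vanishes if and only if $\bar f$ lifts to $Y\to X_C$. Any such lift is an isomorphism by Lemma~\ref{lem_iso}.

To compute this class, represent $\bar f$ \'etale locally by points $\bar g_i$ of $LG_{\bar C}$. Lift them to points $g_i$ of $LG_C$, and lift the elements $\bar g_i^{-1}\bar g_j$ to points $h_{ij}$ of $L^+\calI_C$. Then $g_i^{-1}g_jh_{ij}^{-1}$ lies in $1+\epsilon\frakg$ and represents $o(Y,a,\bar f)$ modulo $\fraki^\spc$. If we replace $a$ by $a+\epsilon\eta$, the loop group does not change, and we may replace $h_{ij}$ by $(1+\epsilon\nu_\eta(h_{ij}))h_{ij}$. Therefore
\begin{equation}\label{eq_obstruction}
o(Y,a+\epsilon\eta,\bar f)=o(Y,a,\bar f)-[\nu_\eta].
\end{equation}

Given $Y$, induction provides $\bar C$ and $\bar f$. Choose any lift $C_a$ of $\bar C$. By \eqref{eq_obstruction} and Corollary~\ref{cor_tangent}, we can adjust $a$ so that the obstruction vanishes. This proves the first assertion.

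Now let $f\colon X_{C_1}\to X_{C_2}$ be an isomorphism. By induction, after composing with an inner automorphism, $\bar f$ is induced by an isomorphism $\bar C_1\simeq\bar C_2$. Choosing uniformizers that match over $\bar A$, we may assume that $C_1=C_a$, $C_2=C_{a+\epsilon\eta}$ and $\bar f=\mathrm{id}$. For $Y=X_{C_1}$, both obstructions in \eqref{eq_obstruction} vanish. Hence $\eta=d\xi$ for some $\xi$, by Corollary~\ref{cor_tangent}. Changing a uniformizer, we may assume that $C_1=C_2$, still with $\bar f=\mathrm{id}$. Then $f$ is given by a vector field on $X$, and it has the required form by the last assertion of Corollary~\ref{cor_tangent}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm_main}]
The assertions about $\Gr_\calI$ follow from Propositions~\ref{prop_family} and~\ref{prop_classification} and Lemma~\ref{lem_covers}.

Let $\calG$ be any parahoric and put $\frakp=\Lie L^+\calG$. The map $X\to\Gr_\calG$ is a flag variety bundle, so pullback along it preserves cohomology. As $\frakg$ has no higher cohomology, we obtain
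\begin{equation}\label{eq_partial}
H^1(\Gr_\calG,T)=H^1(X,\frakg/\frakp)=H^2(X,\frakp).
\end{equation}
If $G$ is split, there are no exceptional roots. By Lemma~\ref{lem_roots}, the finite-dimensional quotients of $\frakp$ then have finite-dimensional cohomology in degrees $0$ and $1$ only. So \eqref{eq_partial} vanishes by the Mittag-Leffler condition. The obstruction argument above now shows that every deformation of $\Gr_\calG$ over $A$ is isomorphic to $\Gr_{\calG,C}$, where $C$ is the cover of degree $1$.
\end{proof}

\begin{example}\label{ex_triality}
Let $G$ be a triality group and let $\calG$ be the parahoric of the origin of $V$. The weights of $\frakp/\fraki^\spc$ are the negative roots of $G_2$. They include $\alpha_0$, $\beta_1$ and $\beta_2$, and the others are acyclic. Hence $H^2(X,\frakp/\fraki^\spc)\neq0$. Since $H^3(X,\fraki^\spc)=0$, formula \eqref{eq_partial} shows that $H^1(\Gr_\calG,T)\neq0$, even if $G$ is tame.
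\end{example}

\end{document}
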